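\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\p{\partial}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[A diamagnetic inequality for all eigenvalues]{A diamagnetic inequality for all Steklov and Laplace eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a magnetic field cannot lower any Steklov or Laplace eigenvalue of a compact Riemannian manifold by more than a factor of $4$. The eigenvalues compared have the same index, and the factor is optimal for every index $k\geq2$. The proof rests on an extension of Wielandt's matrix inequality from the spectral radius to all eigenvalues. As applications, we extend the inequalities of Hersch--Payne--Schiffer, Yang--Yau and Bourguignon--Li--Yau. We also prove a trace inequality for bundles of any rank and apply it to differential forms.
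\end{abstract}
\maketitle

\section{Introduction}
Let $(M^n,g)$ be a compact connected Riemannian manifold with smooth boundary, and let $E\to M$ be a Hermitian vector bundle with a unitary connection $\nabla$. Its Steklov and Laplace eigenvalues are
\begin{equation}\label{eqn-def}
\sigma_k(\nabla)=\inf_{\dim S=k}\ \sup_{0\neq u\in S}\frac{\int_M|\nabla u|^2}{\int_{\p M}|u|^2},\qquad
\lambda_k(\nabla)=\inf_{\dim S=k}\ \sup_{0\neq u\in S}\frac{\int_M|\nabla u|^2}{\int_{M}|u|^2},
\end{equation}
where $S$ runs over the subspaces of $H^1(M;E)$ on which the denominator is positive definite. In statements about $\lambda_k$ the boundary may be empty. When $E$ is a line bundle, these are the \emph{magnetic} eigenvalues. For the trivial connection on the trivial line bundle they are the ordinary eigenvalues
$$0=\sigma_1<\sigma_2\leq\cdots,\qquad 0=\lambda_1<\lambda_2\leq\cdots.$$

Explicit upper bounds for higher eigenvalues begin with Hersch, Payne and Schiffer \cite{HPS}. Using conjugate harmonic functions, they proved
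\begin{equation}\label{eqn-HPS}
\sigma_{k+1}L(\p M)\leq 2\pi k
\end{equation}
for simply connected planar domains, where $L(\p M)$ is the length of the boundary. Yang and Yu \cite{YYu} carried their argument over to differential forms, and Shi and Yu \cite{SY} used it to estimate inverse traces. For an oriented surface of genus $\gamma$ with $b$ boundary components, Karpukhin \cite{K} obtained the bound $2\pi(k+\gamma+b-1)$.

Bounds that do not depend on $b$ are harder, and they are tied to the problem for closed surfaces. Korevaar \cite{Kor} and Hassannezhad \cite{Ha} found such bounds with unspecified constants, the latter of the form $C_1k+C_2\gamma$. On the sphere, Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP} proved the sharp inequality $\lambda_{k+1}\Area\leq8\pi k$, using the existence of maximal metrics and the structure of harmonic spheres. The same bound is sharp for $\sigma_{k+1}L(\p M)$ in genus zero \cite{GL,GKL}. We refer to \cite{CGGS} for a survey.

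For magnetic eigenvalues the corresponding estimates are easy. Holomorphic sections of a line bundle are magnetic ground states, and the Riemann--Roch theorem counts them. What is missing is a way back from magnetic to ordinary eigenvalues that preserves the count.

The diamagnetic inequality \cite{HSU,Si,EO} goes in the right direction. It compares ground state energies and heat traces, and it transfers power-type eigenvalue bounds at the cost of a constant \cite{F}. For individual eigenvalues, the closest earlier result is the comparison principle of Gallot and Meyer \cite{GM}; see also \cite{Bo}. For a bundle of real rank $r$, it loses a factor of order $r^2$ in the eigenvalue and a factor of about $r+1$ in the index. Comparisons for graphs that also lose a factor in the index appear in \cite{BHSV}. As far as we know, no comparison of eigenvalues with the same index was available, with any constant.

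In this paper, we prove such a comparison with the optimal constant.

\begin{thm}\label{thm-main}
Let $\nabla$ be a unitary connection on a Hermitian line bundle over $(M,g)$. Then
\begin{equation}\label{eqn-main}
\sigma_k\leq 4\,\sigma_k(\nabla)\qquad\text{and}\qquad \lambda_k\leq4\,\lambda_k(\nabla)
\end{equation}
for every $k\geq1$. For each $k\geq 2$, the constant $4$ is optimal in both inequalities, even among surfaces of genus zero.
\end{thm}

No assumption is made on the curvature of $g$ or of $\nabla$. In fact, the theorem is a consequence of domination alone. For a Hermitian matrix $A$, write $\kappa_1(A)\geq\kappa_2(A)\geq\cdots$ for its eigenvalues.

\begin{thm}\label{thm-dom}
\begin{enumerate}
\item Let $A$ be a Hermitian and $B$ a real symmetric $N\times N$ matrix with $|A_{xy}|\leq B_{xy}$ for all $x,y$. If $\kappa_k(A)>0$, then
\begin{equation}\label{eqn-matrix}
2\,\kappa_k(A)^2\leq\kappa_1(B)\big(\kappa_1(B)+\kappa_k(B)\big).
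\end{equation}
\item Let $H$ and $H_0$ be self-adjoint operators on a complex space $L^2(X,\mu)$, bounded below and with compact resolvent. Suppose that
\begin{equation}\label{eqn-dom}
|(H+a)^{-1}f|\leq(H_0+a)^{-1}|f|\quad\text{a.e.}
\end{equation}
for all $f$ and all large $a$. Then their eigenvalues, in increasing order, satisfy
\begin{equation}\label{eqn-op}
\lambda_k(H)\geq\tfrac34\lambda_1(H_0)+\tfrac14\lambda_k(H_0)\qquad(k\geq1).
\end{equation}
\end{enumerate}
\end{thm}

When $k=1$, \eqref{eqn-matrix} is Wielandt's inequality and \eqref{eqn-op} is the diamagnetic inequality for the ground state. When $k=2$, equality holds in \eqref{eqn-matrix} if $B$ is the adjacency matrix of a cycle and $A$ is obtained by changing the sign of one edge. Condition \eqref{eqn-dom} holds whenever $|e^{-tH}f|\leq e^{-tH_0}|f|$ for all $t>0$. So part (2) covers magnetic Schr\"odinger operators too (see also Corollary \ref{cor-schr}).

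Next, we apply Theorem \ref{thm-main} to holomorphic line bundles. On a compact K\"ahler manifold $(X,\omega)$ of complex dimension $m$, put
$$\deg E=\int_Xc_1(E)\wedge\frac{\omega^{m-1}}{(m-1)!}.$$

\begin{thm}\label{thm-kahler}
Let $(X,\omega)$ be a compact connected K\"ahler manifold, and let $E$ be a holomorphic line bundle with $\dim H^0(X,E)\geq k\geq1$. Then
\begin{equation}
\lambda_k(X)\Vol(X)\leq8\pi\deg E\quad\text{and}\quad\sigma_k(\Omega)\Vol(\p\Omega)\leq8\pi\deg E
\end{equation}
for every domain $\Omega\subset X$ with smooth nonempty boundary.
\end{thm}

This extends the estimate of Bourguignon, Li and Yau \cite{BLY} to higher eigenvalues. Other bounds in a K\"ahler class were obtained by Kokarev \cite{Ko} and Yuan \cite{Y}. In complex dimension one we get the following.

\begin{cor}\label{cor-surf}
Let $M$ be a compact connected oriented surface of genus $\gamma$ with any number of boundary components, and let $X$ be a closed connected oriented surface of genus $\gamma$. For all metrics and all $k\geq1$, both $\sigma_{k+1}(M)L(\p M)$ and $\lambda_{k+1}(X)\Area(X)$ are at most
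\begin{equation}\label{eqn-surf}
8\pi\left(k+\gamma-\left\lfloor\frac{\gamma}{k+1}\right\rfloor\right).
\end{equation}
\end{cor}

When $\gamma=0$, this gives a short proof of the inequality of \cite{KNPP}. When $k=1$, it is the Yang--Yau bound \cite{YY} in the form $8\pi\lfloor(\gamma+3)/2\rfloor$. The coefficient $8\pi$ of $k$ is optimal in every genus, although we do not claim that \eqref{eqn-surf} is sharp when $\gamma>0$ (see Remark \ref{rem-sharp}).

Finally, for bundles of higher rank we compare traces.

\begin{thm}\label{thm-trace}
Let $\nabla$ be a unitary connection on a Hermitian bundle of rank $r$ over $(M,g)$. Then, for every $k\geq1$,
\begin{equation}
\sum_{j=1}^k\sigma_j\leq\frac2r\sum_{j=1}^{rk}\sigma_j(\nabla),
\end{equation}
and the same holds for the Laplace eigenvalues.
\end{thm}

This is a version of the Gallot--Meyer principle whose constant does not deteriorate with the rank. Its proof gives lower bounds for the traces of Steklov eigenvalues on forms, which complement the upper bounds in \cite{SY}. It also gives a higher dimensional form of \eqref{eqn-HPS} that involves functions only (Corollaries \ref{cor-forms} and \ref{cor-HPS}).

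To prove Theorem \ref{thm-dom}, we minimize an auxiliary quartic function built from the Hopf map. Its second variation, averaged over the unit quaternions $1,i,j,k$, produces a linear space of test functions of exactly the required dimension. Averaging second variations over a family of directions is a device familiar from \cite{LS,FL}. Section 2 contains the preliminaries. Theorem \ref{thm-dom} is proved in Section 3, and \eqref{eqn-main} in Section 4. Section 5 treats Theorem \ref{thm-kahler} and the optimality of the constant $4$. Theorem \ref{thm-trace} and its corollaries are in Section 6.

\section{Preliminaries}
We need Kato's inequality in resolvent form and some identities for the Hopf map. Hermitian products are linear in the first variable.

Let $\mu$ be either the Riemannian measure of $\p M$, or $\rho\,dV$ with $\rho$ positive and continuous on $M$. For $a>0$ and $f\in L^2(\mu;E)$, let $R^\nabla_af=u$ be the unique element of $H^1(M;E)$ such that
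\begin{equation}\label{eqn-weak}
\int_M\ip{\nabla u,\nabla w}\,dV+a\int\ip{u,w}\,d\mu=\int\ip{f,w}\,d\mu
\end{equation}
for all $w\in H^1(M;E)$. We write $R_a$ in the case of the trivial connection. These are compact self-adjoint operators on $L^2(\mu;E)$ and $L^2(\mu)$. When $\mu$ is the boundary measure or $dV$, they are the resolvents of the eigenvalue problems \eqref{eqn-def}. The following lemma is standard; compare \cite{HSU,Si,EO}.

\begin{lem}\label{lem-kato}
We have $|R_a^\nabla f|\leq R_a|f|$. When $\mu=\rho\,dV$, the same holds with $H^1_0$ in place of $H^1$.
\end{lem}
\begin{proof}
Let $u=R^\nabla_af$, $v=R_a|f|$ and $u_\epsilon=(|u|^2+\epsilon^2)^{1/2}$. For smooth $\psi\geq0$, compactly supported in the interior in the Dirichlet case, put $w=\psi u/u_\epsilon$. Since $|du_\epsilon|\leq|\nabla u|$,
$$\re\ip{\nabla u,\nabla w}=\ip{du_\epsilon,d\psi}+\frac{\psi}{u_\epsilon}\big(|\nabla u|^2-|du_\epsilon|^2\big)\geq\ip{du_\epsilon,d\psi}.$$
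Insert $w$ in \eqref{eqn-weak}, let $\epsilon\to0$, and subtract the equation for $v$. This gives
$$\int_M\ip{d(|u|-v),d\psi}\,dV+a\int(|u|-v)\psi\,d\mu\leq0.$$
By density we may take $\psi=(|u|-v)_+$, which therefore vanishes.
\end{proof}

Next, let
$$\tau_0=\begin{pmatrix}i&0\\0&i\end{pmatrix},\quad
\tau_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\tau_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\quad
\tau_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},$$
and let $G=\{I,i\tau_1,i\tau_2,i\tau_3\}\subset SU(2)$. The Hopf map $h:\C^2\to\R^3$ has the components $h_j(s)=\ip{\tau_js,s}$, $j=1,2,3$.

\begin{lem}\label{lem-hopf}
For $s,t\in\C^2$ and $j\in\{1,2,3\}$:
\begin{enumerate}
\item $h(s)\cdot h(t)=2|\ip{s,t}|^2-|s|^2|t|^2$, and in particular $|h(s)|=|s|^2$;
\item $\sum_{U\in G}h(Ut)=0$;
\item the four matrices $\tau_jU$, $U\in G$, are $\tau_0,\tau_1,\tau_2,\tau_3$ up to order and signs.
\end{enumerate}
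\end{lem}
\begin{proof}
We have $2ss^*=|s|^2I+\sum_jh_j(s)\tau_j$. Computing $\tr(ss^*tt^*)$ gives (1). For $\{j,l,m\}=\{1,2,3\}$ we have $\tau_j^2=I$ and $\tau_j\tau_l=-\tau_l\tau_j=\pm i\tau_m$. This gives (3). It also gives $\tau_j+\sum_{l=1}^3\tau_l\tau_j\tau_l=0$, which is (2).
\end{proof}

\section{Proof of Theorem \ref{thm-dom}}
The first part carries the whole argument. The second follows from it by approximation.

\begin{proof}[Proof of (1)]
Add a small positive number to each entry of $B$, and rescale both matrices. By continuity of eigenvalues, we may then assume that $B$ has positive entries and that $\kappa_1(B)=1$. Fix numbers $\alpha,\beta$ with
\begin{equation}\label{eqn-ab}
0<\alpha<\kappa_k(A),\qquad\beta<2\alpha^2-1.
\end{equation}
It suffices to prove that $\kappa_k(B)>\beta$.

By the Perron--Frobenius theorem, $B\phi=\phi$ for a vector $\phi$ with positive entries. Put
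$$a_{xy}=\phi_xA_{xy}\phi_y,\qquad b_{xy}=\phi_xB_{xy}\phi_y,\qquad w_x=\phi_x^2.$$
Then $|a_{xy}|\leq b_{xy}$ and $w_x=\sum_yb_{xy}$. For $t\in\C^N$ and $f\in\R^N$, define
\begin{align*}
Q(t)&=\alpha\sum_xw_x|t_x|^2-\sum_{x,y}a_{xy}\ip{t_y,t_x},\\
Q_0(f)&=\beta\sum_xw_x|f_x|^2-\sum_{x,y}b_{xy}\,f_x\cdot f_y.
\end{align*}
We use the same formulas when $t_x$ and $f_x$ are vectors, which amounts to summing over the components. We write $Q_0(\cdot,\cdot)$ for the associated bilinear form. On scalar functions, the negative index of $Q$ is the number of eigenvalues of $A$ greater than $\alpha$, so it is at least $k$. The negative index of $Q_0$ is the number of eigenvalues of $B$ greater than $\beta$.

For $s=(s_1,\dots,s_N)\in(\C^2)^N$, write $h(s)=(h(s_1),\dots,h(s_N))$ and set
\begin{equation}
\Phi(s)=8\alpha\,Q(s)-Q_0(h(s)).
\end{equation}
Let $s$ be a minimum point of $\Phi$ on the compact set where $|s_x|\leq1$ for all $x$.

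\smallskip
\emph{Step 1: the minimum point is interior.} Suppose that $|s_x|=1$ for some $x$. Replace $s_x$ by $\theta s_x$ with $\theta$ real, so that $h(s_x)$ is replaced by $\theta^2h(s_x)$. Put $z_y=|\ip{s_y,s_x}|$. By Lemma \ref{lem-hopf}(1),
$$h(s_x)\cdot h(s_y)=2z_y^2-|s_y|^2\geq2z_y^2-1.$$
Therefore
\begin{equation*}
\begin{split}
\frac{d\Phi}{d\theta}\Big|_{\theta=1}
&=16\alpha\Big(\alpha w_x-\re\sum_ya_{xy}\ip{s_y,s_x}\Big)\\
&\qquad-4\Big(\beta w_x-\sum_yb_{xy}\,h(s_x)\cdot h(s_y)\Big)\\
&\geq\sum_yb_{xy}\big(16\alpha^2-16\alpha z_y-4\beta+8z_y^2-4\big)\\
&=\sum_yb_{xy}\big(8(z_y-\alpha)^2+4(2\alpha^2-1-\beta)\big).
\end{split}
\end{equation*}
This is positive by \eqref{eqn-ab}. Taking $\theta$ slightly less than $1$ lowers $\Phi$, a contradiction. Hence $|s_x|<1$ for all $x$, and the Hessian of $\Phi$ at $s$ is nonnegative.

\smallskip
\emph{Step 2: averaging the second variation.} Let $t\in(\C^2)^N$ and $U\in G$, with $U$ acting on each $t_x$. Since $U$ is unitary, $Q(Ut)=Q(t)$. At each point $x$,
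$$h_j(s+\epsilon Ut)=h_j(s)+2\epsilon\re\ip{\tau_jUt,s}+\epsilon^2h_j(Ut).$$
The coefficient of $\epsilon^2$ in $\Phi(s+\epsilon Ut)$ is nonnegative by Step 1. That is,
\begin{equation}\label{eqn-second}
8\alpha\,Q(t)-4\sum_{j=1}^3Q_0\big(\re\ip{\tau_jUt,s}\big)-2\,Q_0\big(h(s),h(Ut)\big)\geq0.
\end{equation}
Define a real linear map $F:(\C^2)^N\to(\R^4)^N$ by
$$F(t)_x=\big(\re\ip{\tau_lt_x,s_x}\big)_{l=0,1,2,3}.$$
Now sum \eqref{eqn-second} over $U\in G$. The last terms cancel by Lemma \ref{lem-hopf}(2). By Lemma \ref{lem-hopf}(3), for each $j$ we have $\sum_UQ_0(\re\ip{\tau_jUt,s})=Q_0(F(t))$. We obtain
\begin{equation}\label{eqn-key}
3\,Q_0(F(t))\leq8\alpha\,Q(t)\qquad\text{for all }t\in(\C^2)^N.
\end{equation}

\smallskip
\emph{Step 3: counting dimensions.} Let $S\subset\C^N$ be a complex $k$-dimensional subspace on which $Q$ is negative definite. Then $S\oplus S\subset(\C^2)^N$ has real dimension $4k$, and $Q$ is negative definite on it. By \eqref{eqn-key}, $F$ is injective on $S\oplus S$, and $Q_0$ is negative definite on the image. So the negative index of $Q_0$ on $(\R^4)^N$ is at least $4k$. This index is four times the negative index of $Q_0$ on $\R^N$. Hence $\kappa_k(B)>\beta$.
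\end{proof}

\begin{proof}[Proof of (2)]
After adding a constant to both operators, we may assume that $\lambda_1(H_0)=0$. Fix a large $a$. Then $K=(H+a)^{-1}$ and $K_0=(H_0+a)^{-1}$ are compact and positive definite.

Let $\epsilon>0$ be small, and approximate the first $k$ eigenfunctions of $H$ by simple functions. This gives disjoint sets of finite positive measure whose normalized indicator functions $e_1,\dots,e_N$ have the following property: the matrix $A_{xy}=\ip{Ke_y,e_x}$ satisfies
$$\kappa_k(A)\geq\frac1{a+\lambda_k(H)}-\epsilon>0.$$
Put $B_{xy}=\ip{K_0e_y,e_x}$. By \eqref{eqn-dom}, $|A_{xy}|\leq B_{xy}$. By the min-max principle, $0<\kappa_j(B)\leq(a+\lambda_j(H_0))^{-1}$ for $j\leq N$. Applying (1) and letting $\epsilon\to0$, we get
$$\frac{2a^2}{(a+\lambda_k(H))^2}\leq1+\frac{a}{a+\lambda_k(H_0)}.$$
As $a\to\infty$, the left side is $2-4\lambda_k(H)/a+O(a^{-2})$ and the right side is $2-\lambda_k(H_0)/a+O(a^{-2})$. Hence $\lambda_k(H_0)\leq4\lambda_k(H)$.
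\end{proof}

\section{Proof of Theorem \ref{thm-main}}
Here we prove the inequalities. Their optimality is shown in Section 5, where the relevant connections are constructed.

\begin{proof}[Proof of \eqref{eqn-main}]
Let $\mu$ be the boundary measure or the volume measure. A Borel section of $E$ of unit length identifies $L^2(\mu;E)$ with $L^2(\mu)$ and preserves pointwise norms. Let $H$ and $H_0$ be the operators on $L^2(\mu)$ with resolvents $R_a^\nabla$ and $R_a$. They satisfy \eqref{eqn-dom} by Lemma \ref{lem-kato}, and $\lambda_1(H_0)=0$. So \eqref{eqn-op} gives \eqref{eqn-main}.
\end{proof}

The same argument counts bound states. Let $\mathcal N(q)$ be the supremum of the dimensions of the subspaces of $C_c^\infty(\R^n)$ on which a form $q$ is negative definite.

\begin{cor}\label{cor-schr}
Let $\mathcal A$ be a smooth real $1$-form and $V\geq0$ a continuous function on $\R^n$. Then
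$$\mathcal N\Big(\int|du-i\mathcal Au|^2-V|u|^2\Big)\leq\mathcal N\Big(\int|du|^2-4V|u|^2\Big).$$
\end{cor}
\begin{proof}
Suppose that the first form is negative definite on a $k$-dimensional space. Its elements are supported in a fixed ball $D$ and satisfy $\int|du-i\mathcal Au|^2\leq\theta\int V|u|^2$ for some $\theta<1$. Apply Lemma \ref{lem-kato} and \eqref{eqn-op} on $D$, with the Dirichlet condition and $\mu=(V+\epsilon)dx$. We get a $k$-dimensional subspace of $H^1_0(D)$ on which
$$\int|du|^2\leq4\theta\int(V+\epsilon)|u|^2.$$
For small $\epsilon$, the Poincar\'e inequality shows that the second form is negative definite on this subspace. Finally, approximate a basis by functions in $C_c^\infty(D)$.
\end{proof}

\section{Proof of Theorem \ref{thm-kahler}}
We choose a metric on $E$ whose mean curvature is proportional to the measure in the Rayleigh quotient. In this section $\Delta=\operatorname{div}\operatorname{grad}$.

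\begin{proof}[Proof of Theorem \ref{thm-kahler}]
Fix a smooth Hermitian metric $|\cdot|_0$ on $E$, with curvature $\Theta_0$ and mean curvature $B_0=\Lambda_\omega(i\Theta_0)$. Then $\int_XB_0\,dV=2\pi\deg E$. The metric $|\cdot|^2=e^{-\varphi}|\cdot|_0^2$ has mean curvature $B=B_0+\frac12\Delta\varphi$. For its Chern connection $\nabla$ and any holomorphic section $t$, the Bochner--Kodaira formula reads
\begin{equation}\label{eqn-BK}
\tfrac12\Delta|t|^2=|\nabla t|^2-B|t|^2.
\end{equation}

For the Laplace eigenvalues, let $c=2\pi\deg E/\Vol(X)$ and solve $\frac12\Delta\varphi=c-B_0$. Integrating \eqref{eqn-BK} gives $\int_X|\nabla t|^2=c\int_X|t|^2$ for all $t\in H^0(X,E)$. Hence
\begin{equation}\label{eqn-mag-l}
\lambda_k(\nabla)\Vol(X)\leq2\pi\deg E.
\end{equation}

For the Steklov eigenvalues, let $\mu$ be the Riemannian measure of $\p\Omega$ and let $c=2\pi\deg E/\Vol(\p\Omega)$. The measure $c\mu-B_0\,dV$ has total mass zero, so we can solve
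$$\tfrac12\Delta\varphi=c\mu-B_0\,dV$$
in the sense of distributions. The solution is a single layer potential plus a smooth function. It is therefore continuous, and smooth up to $\p\Omega$ from each side. In particular, $\nabla$ is a smooth unitary connection over $\overline\Omega$.

Let $\nu$ be the outward normal of $\Omega$, and let $\p_\nu^-$ and $\p_\nu^+$ be the normal derivatives from inside and outside. Then $B=0$ off $\p\Omega$, and $\p_\nu^+\varphi-\p_\nu^-\varphi=2c$. Integrating \eqref{eqn-BK} over both sides of $\p\Omega$, we find
$$\int_\Omega|\nabla t|^2\leq\int_X|\nabla t|^2=\frac12\int_{\p\Omega}(\p_\nu^--\p_\nu^+)|t|^2=c\int_{\p\Omega}|t|^2.$$
A nonzero holomorphic section cannot vanish on a real hypersurface. Hence the restriction of $\nabla$ to $\overline\Omega$ satisfies
\begin{equation}\label{eqn-mag-s}
\sigma_k(\nabla)\Vol(\p\Omega)\leq2\pi\deg E.
\end{equation}
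The theorem follows from \eqref{eqn-mag-l}, \eqref{eqn-mag-s} and \eqref{eqn-main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-surf}]
By attaching disks and extending the metric, we may regard $M$ as a domain in a closed oriented surface $X$ of genus $\gamma$. Every such $X$ is K\"ahler. The Brill--Noether existence theorem \cite[Chapter V]{ACGH} provides a line bundle of degree $d$ with at least $k+1$ independent holomorphic sections whenever
$$\gamma-(k+1)(\gamma-d+k)\geq0.$$
This holds for $d=k+\gamma-\lfloor\gamma/(k+1)\rfloor$. Now apply Theorem \ref{thm-kahler}.
\end{proof}

\begin{proof}[Proof of the optimality in Theorem \ref{thm-main}]
Let $k\geq2$. By \cite{CE}, there are metrics on $S^2$ for which $\lambda_k\Area$ tends to $8\pi(k-1)$. They are obtained by joining $k-1$ equal round spheres by thin necks. By \cite{GL}, every closed surface contains smooth domains $\Omega$ for which $\sigma_k(\Omega)L(\p\Omega)$ tends to its value of $\lambda_k\Area$.

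The bundle $E=\mathcal O(k-1)$ on $S^2$ has $k$ independent holomorphic sections. By \eqref{eqn-mag-l} and \eqref{eqn-mag-s}, each of these spheres and domains carries a connection whose normalized $k$-th eigenvalue is at most $2\pi(k-1)$. So $4$ cannot be replaced by a smaller constant in either inequality.
\end{proof}

\begin{rem}\label{rem-sharp}
For $k\geq\gamma$, join $\gamma$ flat equilateral tori and $k-\gamma$ round spheres by thin necks, all scaled to have the same first nonzero eigenvalue. Then $\lambda_{k+1}\Area$ tends to
$$8\pi k+\Big(\frac{8\pi^2}{\sqrt3}-8\pi\Big)\gamma\geq8\pi(k+0.81\gamma).$$
By \cite{GL}, the same value is approached by $\sigma_{k+1}L(\p M)$ in genus $\gamma$. So in this range the coefficient of $k$ in \eqref{eqn-surf} is optimal, and that of $\gamma$ could be lowered by at most $19$ percent.
\end{rem}

\section{Proof of Theorem \ref{thm-trace}}
The test functions are the entries of the square root of a Gram matrix. Related constructions occur in \cite{BRS,BHSV}. We write $\|\cdot\|$ for the Hilbert--Schmidt norm. We use the inequality of Araki and Yamagami \cite{AY}: for matrices $Y,Z$ of the same size,
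\begin{equation}\label{eqn-AY}
\|(Y^*Y)^{1/2}-(Z^*Z)^{1/2}\|\leq\sqrt2\,\|Y-Z\|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-trace}]
We prove slightly more. Let $E$ have any rank, and let $u_1,\dots,u_{rk}$ be smooth sections that are orthonormal in $L^2(\p M;E)$. Suppose that their values at each boundary point span a space of dimension at most $r$. We claim that
\begin{equation}\label{eqn-trace-g}
r\sum_{j=1}^k\sigma_j\leq2\sum_{i=1}^{rk}\int_M|\nabla u_i|^2.
\end{equation}
The theorem follows by taking eigensections.

Define $v(x):\C^{rk}\to E_x$ by $v(x)\xi=\sum_i\xi_iu_i(x)$, and let $W=(v^*v)^{1/2}$. Apply \eqref{eqn-AY} in frames that are parallel along curves. It shows that $W$ is Lipschitz and that
\begin{equation}\label{eqn-dW}
\|dW\|^2\leq2\sum_i|\nabla u_i|^2\quad\text{a.e.}
\end{equation}
Moreover, $\int_{\p M}W^2=I$, and $W$ has rank at most $r$ on $\p M$.

Let $\psi_1,\psi_2,\dots$ be real Steklov eigenfunctions forming an orthonormal basis of $L^2(\p M)$, and put $C_j=\int_{\p M}W\psi_j$. By Parseval's identity, $\sum_j\|C_j\|^2=rk$. A square matrix $Y$ of rank at most $r$ satisfies $|\tr Y|^2\leq r\|Y\|^2$. Hence
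$$\|C_j\|^4=\Big(\int_{\p M}\tr(WC_j)\,\psi_j\Big)^2\leq r\int_{\p M}\tr(C_jW^2C_j)=r\|C_j\|^2,$$
so $\|C_j\|^2\leq r$. Since harmonic extensions minimize energy and the $\sigma_j$ are nondecreasing,
$$\int_M\|dW\|^2\geq\sum_j\sigma_j\|C_j\|^2\geq r\sum_{j=1}^k\sigma_j.$$
Together with \eqref{eqn-dW}, this proves \eqref{eqn-trace-g}. For the Laplace eigenvalues, replace $\p M$ by $M$ throughout.
\end{proof}

Now let $M$ be oriented, and let $\sigma_1^{(p)}\leq\sigma_2^{(p)}\leq\cdots$ be the Steklov eigenvalues on $p$-forms defined by Raulot and Savo \cite{RS2}. These are the min-max values of
$$\int_M\big(|d\eta|^2+|\delta\eta|^2\big)\Big/\int_{\p M}|\eta|^2$$
over $p$-forms with $i_\nu\eta=0$ on $\p M$. The eigenvalue $0$ has multiplicity $b_p$, the $p$-th Betti number of $M$. Let $\mathcal W_p$ be the curvature term in the Weitzenb\"ock formula on $p$-forms.

\begin{cor}\label{cor-forms}
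Let $1\leq p\leq n-1$ and $r=\binom{n-1}{p}$. Suppose that $\mathcal W_p\geq0$, and that the sum of any $p$ principal curvatures of $\p M$ is at least $c$. Then, for every $k\geq1$,
\begin{equation}
\sum_{j=1}^{rk}\sigma_j^{(p)}\geq rkc+\frac r2\sum_{j=1}^k\sigma_j.
\end{equation}
\end{cor}
\begin{proof}
For $i_\nu\eta=0$, the Reilly formula for forms \cite{RS1} and the hypotheses give
$$\int_M\big(|d\eta|^2+|\delta\eta|^2\big)\geq\int_M|\nabla\eta|^2+c\int_{\p M}|\eta|^2.$$
The boundary values of such forms lie in a bundle of rank $r$. Apply \eqref{eqn-trace-g} to the first $rk$ eigenforms.
\end{proof}

\begin{cor}\label{cor-HPS}
Let $n\geq3$. Suppose that $\mathcal W_{n-2}\geq0$, and that the sum of any $n-2$ principal curvatures of $\p M$ is nonnegative. Then, for every $k\geq1$,
\begin{equation}
\sigma_{k+1}^2\leq4\,\lambda_{b_{n-1}+(2n-1)k}(\p M),
\end{equation}
where $0=\lambda_1(\p M)\leq\lambda_2(\p M)\leq\cdots$ are the Laplace eigenvalues of the boundary.
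\end{cor}
\begin{proof}
Apply Corollary \ref{cor-forms} with $p=n-2$, $r=n-1$, $c=0$, and $2k$ in place of $k$. Since $\sum_{j\leq2k}\sigma_j\geq k\sigma_{k+1}$, we get
$$\sigma^{(n-2)}_{2(n-1)k}\geq\tfrac14\sigma_{k+1}>0.$$
In particular, $l=2(n-1)k-b_{n-2}$ is positive. The inequality of Yang and Yu \cite{YYu} (see also \cite{SY}) states that
$$\sigma_{k+1}\,\sigma^{(n-2)}_{b_{n-2}+l}\leq\lambda_{b_{n-1}+k+l}(\p M)\qquad(k,l\geq1).$$
Since $k+l\leq(2n-1)k$, the conclusion follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AY} H. Araki and S. Yamagami, \emph{An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. 81 (1981).
\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves, Vol. I}, Springer, 1985.
\bibitem{BRS} B. Barak, P. Raghavendra and D. Steurer, \emph{Rounding semidefinite programming hierarchies via global correlation}, FOCS 2011.
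\bibitem{Bo} M. Bordoni, \emph{Spectral estimates for Schr\"odinger and Dirac-type operators on Riemannian manifolds}, Math. Ann. 298 (1994).
\bibitem{BLY} J.-P. Bourguignon, P. Li and S.-T. Yau, \emph{Upper bound for the first eigenvalue of algebraic submanifolds}, Comment. Math. Helv. 69 (1994).
\bibitem{BHSV} R.-D. Buhai, Y. Hua, D. Steurer and A. V\'ari-Kakas, \emph{Finding colorings in one-sided expanders}, 2025.
\bibitem{CE} B. Colbois and A. El Soufi, \emph{Extremal eigenvalues of the Laplacian in a conformal class of metrics: the `conformal spectrum'}, Ann. Global Anal. Geom. 24 (2003).
\bibitem{CGGS} B. Colbois, A. Girouard, C. Gordon and D. Sher, \emph{Some recent developments on the Steklov eigenvalue problem}, Rev. Mat. Complut. 37 (2024).
\bibitem{EO} A. F. M. ter Elst and E. M. Ouhabaz, \emph{The diamagnetic inequality for the Dirichlet-to-Neumann operator}, Bull. Lond. Math. Soc. 54 (2022).
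\bibitem{F} R. L. Frank, \emph{Remarks on eigenvalue estimates and semigroup domination}, Contemp. Math. 500 (2009).
\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{A new, rearrangement-free proof of the sharp Hardy--Littlewood--Sobolev inequality}, Oper. Theory Adv. Appl. 219 (2012).
\bibitem{GM} S. Gallot and D. Meyer, \emph{D'un r\'esultat hilbertien \`a un principe de comparaison entre spectres. Applications}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
\bibitem{GKL} A. Girouard, M. Karpukhin and J. Lagac\'e, \emph{Continuity of eigenvalues and shape optimisation for Laplace and Steklov problems}, Geom. Funct. Anal. 31 (2021).
\bibitem{GL} A. Girouard and J. Lagac\'e, \emph{Large Steklov eigenvalues via homogenisation on manifolds}, Invent. Math. 226 (2021).
\bibitem{Ha} A. Hassannezhad, \emph{Conformal upper bounds for the eigenvalues of the Laplacian and Steklov problem}, J. Funct. Anal. 261 (2011).
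\bibitem{HPS} J. Hersch, L. E. Payne and M. M. Schiffer, \emph{Some inequalities for Stekloff eigenvalues}, Arch. Rational Mech. Anal. 57 (1974).
\bibitem{HSU} H. Hess, R. Schrader and D. A. Uhlenbrock, \emph{Domination of semigroups and generalization of Kato's inequality}, Duke Math. J. 44 (1977).
\bibitem{K} M. Karpukhin, \emph{Bounds between Laplace and Steklov eigenvalues on nonnegatively curved manifolds}, Electron. Res. Announc. Math. Sci. 24 (2017).
\bibitem{KNPP} M. Karpukhin, N. Nadirashvili, A. Penskoi and I. Polterovich, \emph{An isoperimetric inequality for Laplace eigenvalues on the sphere}, J. Differential Geom. 118 (2021).
\bibitem{Ko} G. Kokarev, \emph{Bounds for Laplace eigenvalues of K\"ahler metrics}, arXiv:1801.02276.
\bibitem{Kor} N. Korevaar, \emph{Upper bounds for eigenvalues of conformal metrics}, J. Differential Geom. 37 (1993).
\bibitem{LS} H. B. Lawson and J. Simons, \emph{On stable currents and their application to global problems in real and complex geometry}, Ann. of Math. 98 (1973).
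\bibitem{RS1} S. Raulot and A. Savo, \emph{A Reilly formula and eigenvalue estimates for differential forms}, J. Geom. Anal. 21 (2011).
\bibitem{RS2} S. Raulot and A. Savo, \emph{On the first eigenvalue of the Dirichlet-to-Neumann operator on forms}, J. Funct. Anal. 262 (2012).
\bibitem{SY} Y. Shi and C. Yu, \emph{Trace and inverse trace of Steklov eigenvalues}, J. Differential Equations 261 (2016).
\bibitem{Si} B. Simon, \emph{Kato's inequality and the comparison of semigroups}, J. Funct. Anal. 32 (1979).
\bibitem{YYu} L. Yang and C. Yu, \emph{A higher dimensional generalization of Hersch--Payne--Schiffer inequality for Steklov eigenvalues}, J. Funct. Anal. 272 (2017).
\bibitem{YY} P. C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa 7 (1980).
\bibitem{Y} Y. Yuan, \emph{Upper bounds of the Laplace spectrum on compact K\"ahler manifolds}, arXiv:2609.15593.
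\end{thebibliography}
\end{document}
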